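\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\Sac}{\Sigma_{\rm ac}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Absolutely continuous spectrum and prediction]
{Absolutely continuous spectrum of Schr\"odinger operators with slowly decaying potentials and prediction of the potential from its past}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a one-dimensional Schr\"odinger operator can have absolutely continuous spectrum only if its potential is predictable from its past at a definite rate. On the lattice, a single prediction rule has errors in $\ell^p$, for some finite $p$, on every potential with a given bound and with absolutely continuous spectrum. For decaying random potentials with arbitrary dependence we obtain a sharp bound on the prediction errors. As an application, let $X$ be any bounded nondeterministic ergodic process and let $a$ decrease to zero. Then $-d^2/dx^2+aX$ has absolutely continuous spectrum if and only if $a\in L^2$. If $a(x)\asymp x^{-\alpha}$ with $\alpha<\frac12$, the spectrum is pure point for almost every boundary condition.
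\end{abstract}

\maketitle

\section*{Introduction}

This paper is about necessary conditions for the presence of absolutely continuous spectrum. We consider the operator
\begin{equation}\label{cont}
H=-\frac{d^2}{dx^2}+V(x)
\end{equation}
on $L^2(0,\infty)$ and its lattice version
\begin{equation}\label{latt}
(Hu)(n)=u(n+1)+u(n-1)+V(n)u(n)
\end{equation}
on $\ell^2(\{1,2,\dots\})$, with a bounded real potential $V$. If $V$ tends to zero, the essential spectrum is that of the free operator. One would like to know how slowly $V$ may decay before the absolutely continuous spectrum is lost, and which feature of $V$ causes the loss.

The sufficient conditions are well understood. Kiselev proved that the absolutely continuous spectrum survives if $|V(x)|\le C(1+x)^{-\alpha}$ with $\alpha>\frac34$ \cite{Kis1}, and then with $\alpha>\frac23$ \cite{Kis2}. Christ and Kiselev \cite{CK} and Remling \cite{R1} reached $\alpha>\frac12$. Deift and Killip \cite{DK} showed that $V\in L^2$ is enough. Outside $L^2$ the spectrum can still be absolutely continuous if the potential has some structure, such as bounded variation \cite{We} or a small Fourier transform on an interval \cite{Kil}.

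That $L^2$ cannot be enlarged is known from special models. These include the sparse potentials of Pearson \cite{Pe} and the independent decaying random potentials of \cite{S1,DSS,KLS}. They also include the model of Kotani and Ushiroya \cite{KU}, in which $V=aX$ and $X$ is a function of Brownian motion on a compact manifold. The last of these is the benchmark against which \cite{Kis2} measures its results. The proofs use sparseness, independence or the Markov property to average the Pr\"ufer phase.

There is also a general obstruction. Kotani \cite{Ko} (see \cite{S2} for the lattice) proved that an ergodic potential with absolutely continuous spectrum is determined by its past. Remling's Oracle Theorem \cite{R2} extends this to individual potentials: far from the origin, $V(n)$ can be predicted from the preceding values to any fixed accuracy. Neither theorem gives a rate. For this reason they say nothing about decaying potentials, for which the prediction zero is eventually correct to any fixed accuracy.

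We supply the rate. On the lattice we construct one prediction rule whose errors belong to $\ell^p$ whenever there is absolutely continuous spectrum. The exponent $p$ depends only on the harmonic measure of that spectrum. For decaying random potentials we show that the squared prediction errors, summed up to $N$, grow at most like a power less than one of $\sum_{n\le N}\EE V(n)^2$, and we find the optimal power. In particular, the Deift--Killip condition turns out to be necessary as well as sufficient for $V=aX$, where $a$ decreases to zero and $X$ is \emph{any} bounded nondeterministic ergodic process. When $a$ decays like a power slower than $x^{-1/2}$, we prove localization. No mixing or smoothness of any kind is assumed.

The method is as follows. Each newly revealed value of $V$ changes our best guess for the Weyl function. These changes are square summable, because they are increments of a martingale or of projections onto shrinking convex sets. At energies where the transfer matrices are bounded, the same is true of the Weyl function seen from the current site. At the other energies we bound the changes by relative entropy and a trace formula. Subharmonicity then carries these bounds to a complex energy at which the Weyl function reads off the next value of $V$.

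Several ingredients come from earlier work. Recovering the potential from values of the Weyl function on a set of positive measure is Kotani's idea. Bounding entropy by the growth of a matrix product is due to Ledrappier \cite{Le}. Selecting a solution of a truncated moment problem by convex minimization is a classical device; see \cite{BGL}. The removal of resonant energies by a weak type estimate is standard in localization theory, and Kr\"uger \cite{Kr} used energy removal for general ergodic potentials.

Section 1 contains the statements and the facts about transfer matrices that we need. Section 2 develops the new technique and proves the deterministic theorem. Section 3 contains the applications to decaying potentials and the examples showing sharpness.

\section{Main results and basic technique}

We treat (\ref{cont}) and (\ref{latt}) in parallel, and put $\Lambda=(0,\infty)$ in the first case and $\Lambda=(-2,2)$ in the second. The boundary condition is Dirichlet unless we say otherwise. On the lattice, a change of boundary condition means adding a real constant to $V(1)$. We write $\Sac$ for the essential support of the absolutely continuous part of the spectral measure. The transfer matrix from $l$ to $n$ is denoted by $T(l,n)$.

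Let $X$ be a real stationary ergodic process, indexed by $\mathbb Z$ or by $\mathbb R$ and jointly measurable in the latter case. We call $X$ \emph{nondeterministic} if, for at least one of the two half-lines, the restriction of $X$ to that half-line does not almost surely determine $X$.

\begin{theorem}\label{t:main}
Let $X$ be a bounded nondeterministic stationary ergodic process. Let $a>0$ be a nonincreasing function on $[0,\infty)$ tending to zero, and put $V=aX$. For both operators the following holds almost surely.

{\rm (a)} If $a\in L^2$, then $\Sac=\Lambda$ up to a null set. If $a\notin L^2$, there is no absolutely continuous spectrum.

{\rm (b)} Suppose that $a(x)\asymp x^{-\alpha}$ for large $x$, where $0<\alpha<\frac12$. Then for a.e.\ $E\in\Lambda$,
\[
\log\|T(0,n)\|=n^{1-2\alpha+o(1)},
\]
and there is a solution of $Hu=Eu$ that decays like $\exp(-n^{1-2\alpha+o(1)})$. For a.e.\ boundary condition the spectrum is pure point, and the eigenfunctions with energy in $\Lambda$ decay at this rate.
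\end{theorem}

The first sentence of (a) is the theorem of Deift and Killip; the rest is what we prove. The hypothesis on $X$ cannot be dropped, as constant $X$ shows. It holds, for instance, for every finitely valued process of positive entropy. It also holds for $X(n)=f(2^n\theta)$, where $f$ is any bounded measurable function on $\mathbb R/\mathbb Z$ that is not a.e.\ constant.

The next results are the general criteria. We state them on the lattice. Let
\[
d\omega_R=\frac{dE}{\pi\sqrt{R^2-E^2}}
\]
be the equilibrium measure of $[-R,R]$.

\begin{theorem}\label{t:oracle}
For every $R>2$ there are Borel functions $\Delta_n:[2-R,R-2]^{n-1}\to[-R,R]$, $n\ge1$, with the following property. If $|V|\le R-2$, the operator {\rm(\ref{latt})} has absolutely continuous spectrum, and $p>2/\omega_R(\Sac)$, then
\[
\sup_{l\ge0}\ \sum_{n=1}^\infty\bigl|V(l+n)-\Delta_n\bigl(V(l+1),\dots,V(l+n-1)\bigr)\bigr|^p<\infty .
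\]
\end{theorem}

The rule depends on neither $V$ nor $\Sac$. Unlike Remling's oracle, it uses an unbounded stretch of the past. However, one can average $\Delta_1,\dots,\Delta_L$, each applied to the most recent values. This gives a rule that looks back fewer than $L$ sites. By convexity and the supremum over $l$, the $p$-th power of its error has upper Ces\`aro mean $O(1/L)$.

A random potential is \emph{adapted} to a filtration $(\FF_n)$ if its restriction to $(0,n]$ is $\FF_n$-measurable for every $n$. On the lattice we put
\[
e_n=V(n)-\EE[V(n)\mid\FF_{n-1}],\qquad \sigma_n^2=\EE[e_n^2\mid\FF_{n-1}].
\]

\begin{corollary}\label{c:var}
Let $V$ be any adapted lattice potential with $|V|\le R-2$. Almost surely, either $\omega_R(\Sac)=0$, or $\sum\sigma_n^p<\infty$ for all $p>2/\omega_R(\Sac)$. In particular, if $\sigma_n\ge cn^{-\beta}$, then $\omega_R(\Sac)\le2\beta$.
\end{corollary}

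For ergodic potentials, the corollary recovers Kotani's theorem that absolutely continuous spectrum implies determinism. For decaying potentials we can compare the errors with the size of $V$.

\begin{theorem}\label{t:rel}
Let $V$ be an adapted lattice potential whose modulus is bounded by a nonrandom sequence tending to zero. Suppose that $M_N=\sum_{n\le N}\EE V(n)^2\to\infty$. Then almost surely
\begin{equation}\label{rel}
\limsup_{N\to\infty}\frac{\log\bigl(1+\sum_{n\le N}e_n^2\bigr)}{\log M_N}\le1-\omega_2(\Sac).
\end{equation}
\end{theorem}

The dependence on the size of $\Sac$ in these results is real.

\begin{theorem}\label{t:sharp}
{\rm (a)} For every $\theta\in(0,1)$ there is a potential as in Theorem \ref{t:rel} for which, almost surely, $\omega_2(\Sac)=\theta$ and equality holds in {\rm(\ref{rel})}.

{\rm (b)} For every $p<\infty$ there is an interval $S$ with the following property. Given any $R>2$ and any functions $\Delta_n$, there is a potential $V\to0$ with $|V|\le R-2$ such that $\Sac$ contains almost all of $S$ and
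\[
\sum_n\bigl|V(n)-\Delta_n(V(1),\dots,V(n-1))\bigr|^p=\infty .
\]
\end{theorem}

We now fix notation. For a solution of $Hu=zu$, put $\mathbf u(n)=(u'(n),u(n))^t$ in the continuum and $\mathbf u(n)=(-u(n+1),u(n))^t$ on the lattice. The transfer matrix is defined by $\mathbf u(n)=T(l,n)\mathbf u(l)$, and it has determinant one. The \emph{slope} of a vector is the ratio of its first entry to its second, and matrices act on slopes as M\"obius maps.

For $\im z>0$, the map $T(l,n)^{-1}$ sends the upper half-plane into itself, and $T(l,n)$ does the same for the lower half-plane. The Weyl function $m_n(z)$ is the slope of $\mathbf u(n)$ for the square integrable solution. It depends only on the potential to the right of $n$, and
\begin{equation}\label{mob}
m_n=T(l,n)\cdot m_l .
\end{equation}
Up to a null set, $\Sac$ is the set of $E$ where $m_0(E+i0)$ is finite and has positive imaginary part. We denote the free Weyl function by $m_*$.

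Put $\phi(w)=(w-i)/(w+i)$. If $M\in SL_2(\mathbb R)$, then $\phi\circ M\circ\phi^{-1}$ is an automorphism of the unit disc. Its derivative is at most $\|M\|^2$ in modulus on the closed disc.

A \emph{window} is an interval $J=(l,r]$ with integer endpoints. We write $\|V\|_J$ for the $L^2$ or $\ell^2$ norm of $V$ on $J$. Let $m$ be the Weyl function at $l$ for the truncated potential $V\chi_J$, and set
\begin{equation}\label{gam}
\gamma_J(E)=\log\frac{|m-\overline{m_*}|^2}{4\im m\,\im m_*}\ge0,\qquad E\in\Lambda .
\end{equation}
Then $e^{-\gamma_J}$ is the transmission probability through $V\chi_J$. On a compact interval $I\subset\Lambda$, the difference $\gamma_J-2\log\|T(l,r)\|$ is bounded by a constant depending only on $I$.

We use two facts from \cite{DK}; see also \cite{KS} for the lattice. The first is the trace inequality
\begin{equation}\label{DK}
\int_I\gamma_J(E)\,dE\le C_I\|V\|_J^2 .
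\end{equation}
The second follows from semicontinuity of entropy and is needed only for the examples. If $\int_I\gamma_{(0,r]}\,dE$ stays bounded along a sequence $r\to\infty$, then $\Sac$ contains almost all of $I$.

The next lemma says that, at most energies, the growth of a transfer matrix cannot be undone later. Part (ii) is essentially due to Last and Simon \cite{LS}.

\begin{lemma}\label{l:junction}
Let $V$ be bounded, let $I$ be a compact interval, and let $\nu$ be a measure on $I$ with bounded density. For measurable $S\subset I$ put
\[
L_S(l,n)=\int_S\log\|T(l,n)\|\,d\nu\ge0 .
\]

{\rm (i)} For integers $0\le l\le n\le r$ and $t>0$,
\begin{equation}\label{weak}
\bigl|\{E\in I:\ \|T(l,n)\|\,\|T(n,r)\|>t\|T(l,r)\|\}\bigr|\le C/t .
\end{equation}
Consequently, for every $S$,
\begin{equation}\label{super}
L_S(l,n)+L_S(n,r)\le L_S(l,r)+C .
\end{equation}
The constants depend only on $I$, $\nu$ and a bound for $V$.

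{\rm (ii)} Up to a null set, $\Sac\cap I$ is an increasing union of sets $S$ for which $\sup_{l\le n}L_S(l,n)<\infty$.
\end{lemma}

\begin{proof}
(i) We may assume that $n<r$. Let
\[
\mathbf v=T(l,n)(-i,1)^t,\qquad \mathbf v'=T(n,r)^{-1}(i,1)^t,
\]
and denote their slopes by $-w_-$ and $w_+$. Both $w_\pm$ map the upper half-plane into itself. Hence
\[
Q=\frac1{1-\phi(w_+)\phi(w_-)}=\frac{(w_++i)(w_-+i)}{2i(w_++w_-)}
\]
has positive real part there. At $z=i$, the value $w_+$ lies in a compact subset of the upper half-plane that depends only on the bound for $V$. Thus $|Q(i)|\le C$, and Kolmogorov's weak type inequality gives $|\{E\in I:|Q|>t\}|\le C/t$.

If $\im w\ge0$, then $1+|w|^2\le|w+i|^2$. Therefore
\begin{equation}\label{wr}
|\mathbf v|\,|\mathbf v'|\le2|Q|\,|\det(\mathbf v,\mathbf v')| .
\end{equation}
At real energies the matrices are real, so $|\mathbf v|\ge\|T(l,n)\|$ and $|\mathbf v'|\ge\|T(n,r)\|$. Applying $T(n,r)$ to both vectors shows that $|\det(\mathbf v,\mathbf v')|\le2\|T(l,r)\|$. This proves (\ref{weak}). Since $\int_I\log^+|Q|\,d\nu\le C$, it also proves (\ref{super}).

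(ii) Let $S=\{E\in I:\im m_0\ge\epsilon,\ |m_0|\le1/\epsilon\}$. Repeat the argument with $l=0$ and $\mathbf v'=T(0,n)(m_0,1)^t$, so that $w_+=m_n$. Now $|\det(\mathbf v,\mathbf v')|=|m_0+i|$, and $|\mathbf v'|\ge c_\epsilon\|T(0,n)\|$ on $S$. By (\ref{wr}), $\|T(0,n)\|^2\le C_\epsilon|Q|$ on $S$. Hence $L_S(0,n)$ is bounded in $n$. Finally, $\|T(l,n)\|\le\|T(0,l)\|\,\|T(0,n)\|$.
\end{proof}

\section{Prediction and the Weyl function}

On the lattice we use the Szeg\H o map to turn a Weyl function into a bounded function on the disc. Let $\mu$ be a probability measure on $[-R,R]$, and let $m(z)=\int(E-z)^{-1}d\mu(E)$. For $|\zeta|<1$ put $z=\frac R2(\zeta+\zeta^{-1})$ and
\begin{equation}\label{szego}
F(\zeta)=\frac R2(\zeta-\zeta^{-1})\,m(z)=\int\frac{(1-\zeta^2)\,d\mu(E)}{1-2\zeta E/R+\zeta^2},
\qquad f(\zeta)=\frac1\zeta\,\frac{F(\zeta)-1}{F(\zeta)+1}.
\end{equation}
We call $f$ the \emph{Schur function} of $\mu$.

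By the Herglotz representation, $\mu\mapsto f$ is a bijection onto the set $\KK_1$ of analytic functions on the disc that are bounded by one and have real Taylor coefficients. The moments of $\mu$ of orders $1,\dots,k$ and the first $k$ Taylor coefficients of $f$ determine each other. In particular,
\begin{equation}\label{f0}
f(0)=\frac1R\int E\,d\mu(E).
\end{equation}
At $\zeta=e^{-i\theta}$, $0<\theta<\pi$, the boundary values are
\begin{equation}\label{bv}
\zeta f(\zeta)=\phi\bigl(s\,m(E+i0)\bigr),\qquad E=R\cos\theta,\quad s=\sqrt{R^2-E^2}.
\end{equation}
On the other half of the circle they are obtained by conjugation. Normalized arc length on the circle corresponds to the measure $\omega_R$.

Suppose that $E$ stays in a compact subset of $(-R,R)$. By (\ref{mob}),
\begin{equation}\label{tau}
\phi(s\,m_n)=\tau\bigl(\phi(s\,m_l)\bigr),\qquad \sup_{|w|\le1}|\tau'(w)|\le C\|T(l,n)\|^2,
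\end{equation}
where the disc automorphism $\tau$ depends only on $E$ and on the potential in $(l,n]$. The same holds in the continuum with $s=1$.

\begin{proof}[Proof of Theorem \ref{t:oracle}]
The values $V(1),\dots,V(n-1)$ determine the moments of the spectral measure of $H$ up to order $2n-2$. Let $\KK_n$ be the set of Schur functions of all probability measures on $[-R,R]$ with these moments. It consists of the elements of $\KK_1$ with $2n-2$ prescribed Taylor coefficients. Hence it is a nonempty closed convex subset of the Hardy space $H^2$. Let $g_n$ be its element of least norm.

The measure corresponding to any element of $\KK_n$ has a Jacobi matrix of size at least $n$ and of norm at most $R$. The first $n-1$ diagonal entries of this matrix are $V(1),\dots,V(n-1)$, and the first $n-1$ off-diagonal entries equal one. We define $\Delta_n$ to be the $n$-th diagonal entry of the Jacobi matrix corresponding to $g_n$.

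To see that $\Delta_n$ is Borel, let $c_k$ be the prescribed coefficients. Then $g_n$ is the limit as $j\to\infty$ of the minimizers over $\KK_1$ of $\|f\|^2+j\sum_k|\hat f(k)-c_k|^2$. These minimizers depend continuously on the $c_k$.

Since $g_{n+1}\in\KK_{n+1}\subset\KK_n$, the minimality of $g_n$ gives $\langle g_n,g_{n+1}-g_n\rangle\ge0$. Hence
\begin{equation}\label{pyth}
\sum_{n\ge1}\|g_{n+1}-g_n\|^2\le\sum_{n\ge1}\bigl(\|g_{n+1}\|^2-\|g_n\|^2\bigr)\le1 .
\end{equation}

Now delete the first $n-1$ rows and columns from the Jacobi matrices of $g_n$ and $g_{n+1}$. The remaining matrices have norm at most $R$. Call the Schur functions of their spectral measures $u$ and $v$. By (\ref{f0}), $u(0)=\Delta_n/R$ and $v(0)=V(n)/R$. The deleted parts are the same, so (\ref{bv}) and (\ref{tau}) apply to both with the same $\tau$. Thus on the circle
\[
|u-v|\le2\quad\text{a.e.},\qquad |u-v|\le C\|T(0,n-1)\|^2\,|g_{n+1}-g_n|,
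\]
the second bound holding for a.e.\ $E$ in any fixed compact interval $I\subset(-R,R)$.

Apply Lemma \ref{l:junction}(ii) with $\nu=\omega_R$. We obtain $I$ and $S\subset I$ such that $L_S$ is bounded and $\vartheta=\omega_R(S)\ge2/p$. Subharmonicity of $\log|u-v|$, followed by Jensen's inequality on $S$, gives
\[
|V(n)-\Delta_n|\le R\exp\int\log|u-v|\,d\omega_R
\le Ce^{2L_S(0,n-1)}\Bigl(\frac{\|g_{n+1}-g_n\|^2}{\vartheta}\Bigr)^{\vartheta/2}.
\]
Since $p\vartheta\ge2$, the claim for $l=0$ follows from (\ref{pyth}). For general $l$, apply the same argument to $V(l+\cdot)$ with the same set $S$. The only change is that $L_S(0,n-1)$ becomes $L_S(l,l+n-1)$, which is bounded uniformly in $l$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:var}]
Fix a rational $p>2$ and put $Z_n=|V(n)-\Delta_n|^p$. These variables are bounded, nonnegative and adapted. By L\'evy's conditional Borel--Cantelli lemma, $\sum\EE[Z_n\mid\FF_{n-1}]$ converges almost surely on the event where $\sum Z_n$ converges. Since $\Delta_n$ is $\FF_{n-1}$-measurable, $\sigma_n^p\le\EE[Z_n\mid\FF_{n-1}]$. Now apply Theorem \ref{t:oracle}.
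\end{proof}

In the proof above, we used only the trivial bound $|u-v|\le2$ outside $S$. For decaying potentials this must be replaced by a bound proportional to the size of $V$. The martingale version of the argument allows this.

Let $V$ be an adapted potential bounded by a nonrandom constant. Fix a window $J=(l,r]$ and a compact interval $I\subset\Lambda$. For the rest of this section, $m_n$ denotes the Weyl function of the truncated potential $V\chi_J$. We choose a convex domain $G$, a base point $o\in G$, and functions $f_n$ on $\overline G$ as follows.

\emph{In the continuum}, $G$ is the upper half-disc with diameter $I$, the point $o\in G$ is arbitrary, and $f_n=\phi(m_n)$.

\emph{On the lattice}, we assume that $I=[-E_1,E_1]$ and that $|V|\le R-2$ on $J$. We take $G=\{|\zeta|<1,\ |\re\zeta|<E_1/R\}$ and $o=0$. The function $f_n$ is obtained from $m_n$ by (\ref{szego}).

In both cases $f_n$ is analytic in $G$, continuous on $\overline G$ and bounded by one. Let $\Gamma$ be the part of $\partial G$ that corresponds to the energies in $I$. It is the diameter in the first case and two conjugate arcs in the second. Let $\nu$ be the harmonic measure of $G$ at $o$. It has a bounded density, which is positive and continuous away from the corners. We also write $\nu$ for the image of $\nu|_\Gamma$ on $I$, and we use this measure in the definition of $L_S$.

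For integers $n\in J$ define
\[
h_n=\EE[f_{n-1}\mid\FF_n]-\EE[f_{n-1}\mid\FF_{n-1}].
\]
We take conditional expectations with respect to regular conditional distributions of $V\chi_J$. Then $h_n$ is analytic in $G$ and continuous on $\overline G$. On the lattice, (\ref{f0}) gives
\begin{equation}\label{h0}
h_n(o)=e_n/R .
\end{equation}

\begin{proposition}\label{p:key}
There are random variables $A,B\ge0$ with
\[
\EE A\le C,\qquad \EE B\le C\,\EE\|V\|_J^2,
\]
such that almost surely the following holds for all measurable $S\subset I$ simultaneously:
\begin{equation}\label{key}
\sum_{n\in J}|h_n(o)|^2\le C\,e^{2L_S(l,r)}\,A^{\nu(S)}B^{1-\nu(S)} .
\end{equation}
The constant $C$ depends only on $I$, $R$, $o$ and the bound for $V$.
\end{proposition}

\begin{proof}
\emph{Real energies.} Fix a point of $\Gamma$ with energy $E$, and put $w=\phi(s\,m_l(E))$. This is an $\FF_r$-measurable point of the open unit disc. By (\ref{tau}), $\phi(s\,m_{n-1})=\tau_n(w)$, where $\tau_n$ is an $\FF_{n-1}$-measurable automorphism. Hence
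\begin{equation}\label{hn}
|h_n|=\bigl|\EE[\tau_n(w)\mid\FF_n]-\EE[\tau_n(w)\mid\FF_{n-1}]\bigr| .
\end{equation}
We estimate this in two ways.

First expand $\tau_n(w)=\sum_k\hat\tau_n(k)w^k$, and put
\[
D_n=\sum_{k\ge1}k^{-2}\bigl|\EE[w^k\mid\FF_n]-\EE[w^k\mid\FF_{n-1}]\bigr|^2 .
\]
The mean of $|\tau_n'|$ over the circle equals one, so $\sum k^2|\hat\tau_n(k)|^2\le\sup|\tau_n'|$. The Cauchy--Schwarz inequality and the orthogonality of martingale differences give
\begin{equation}\label{first}
|h_n|^2\le C\|T(l,n-1)\|^2D_n,\qquad \sum_{n\in J}\EE D_n\le\sum_{k\ge1}k^{-2}<2 .
\end{equation}

For the second estimate, let $P_w$ be the Poisson kernel at $w$, regarded as a probability density on the circle. Put $p_n=\EE[P_w\mid\FF_n]$. For a fixed window, these densities are bounded above and below by positive constants. Since $\tau_n(w)=\int\tau_nP_w$, formula (\ref{hn}) gives
\[
|h_n|=\Bigl|\int\tau_n\,(p_n-p_{n-1})\Bigr|\le\|p_n-p_{n-1}\|_1 .
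\]
Write $\mathcal H(p|q)=\int p\log(p/q)$ for relative entropy. By Pinsker's inequality, $|h_n|^2\le2\mathcal H(p_n|p_{n-1})$. Let $p_*$ be the Poisson kernel at $\phi(s\,m_*)$. Since $p_n$ is a martingale,
\[
\EE\,\mathcal H(p_n|p_{n-1})=\EE\,\mathcal H(p_n|p_*)-\EE\,\mathcal H(p_{n-1}|p_*).
\]
The sum over $n\in J$ telescopes, and it is at most $\EE\,\mathcal H(P_w|p_*)$. We have $\mathcal H(P_w|P_0)=-\log(1-|w|^2)$. By M\"obius invariance, $\mathcal H(P_w|p_*)$ is therefore exactly the quantity (\ref{gam}). Thus
\begin{equation}\label{second}
\sum_{n\in J}\EE|h_n|^2\le2\,\EE\gamma_J(E).
\end{equation}

\emph{Complex energies.} Consider a point of $\partial G\setminus\Gamma$ with energy $z$, and put $y=|\im z|$. We claim that for $y>0$,
\begin{equation}\label{cplx}
\sum_{l\le n<r}|m_n-m_*|^2\le Cy^{-4}\|V\|_J^2 .
\end{equation}
Let $V_n(t)=(V\chi_J)(n+t)$ for $t>0$.

On the lattice, let $g=(H_0-z)^{-1}\delta_1$, where $H_0$ is the free operator. The resolvent identity gives $|m_n-m_*|\le y^{-1}\|V_ng\|$. Also $\sum_n\|V_ng\|^2\le y^{-2}\|V\|_J^2$, and the claim follows.

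In the continuum, let $k=\sqrt z$ and $g(t)=e^{ikt}$, and note that $\im k\ge cy$. Let $H_n$ be the Dirichlet operator with potential $V_n$. Its Weyl solution is $g-(H_n-z)^{-1}V_ng$. Computing the Wronskian with $g$, we find
\begin{equation}\label{born}
m_n-m_*=-\int_0^\infty V_n(t)e^{2ikt}\,dt+\rho_n,\qquad |\rho_n|\le y^{-1}\|V_ng\|^2 .
\end{equation}
Since $\|g\|\le Cy^{-1/2}$, this gives $|m_n-m_*|\le Cy^{-3/2}\|V_ng\|$. Also $\sum_n\|V_ng\|^2\le Cy^{-1}\|V\|_J^2$, and the claim follows again.

Let $f_*$ be the function corresponding to $m_*$. On $\partial G\setminus\Gamma$ we have $|f_n-f_*|\le C|m_n-m_*|$. Moreover, $\EE|h_n|^2\le\EE|f_{n-1}-f_*|^2$. Therefore
\begin{equation}\label{third}
y^4\sum_{n\in J}\EE|h_n|^2\le C\,\EE\|V\|_J^2 .
\end{equation}

\emph{Subharmonicity.} Define a weight $\kappa$ on $\partial G$ by $\kappa=1$ on $\Gamma$ and $\kappa=y^4$ elsewhere. The function $\log\kappa$ has only finitely many logarithmic singularities, so it is $\nu$-integrable. Put
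\[
A_n=\int_\Gamma D_n\,d\nu,\qquad B_n=\int_{\partial G}\kappa|h_n|^2\,d\nu,\qquad A=\sum_{n\in J}A_n,\qquad B=\sum_{n\in J}B_n .
\]
By (\ref{first}), $\EE A\le2$. By (\ref{second}), (\ref{DK}) and (\ref{third}), $\EE B\le C\,\EE\|V\|_J^2$.

Let $S\subset I$ and $\vartheta=\nu(S)$. We start from
\[
\log|h_n(o)|^2\le\int_{\partial G}\log|h_n|^2\,d\nu .
\]
On the part of the boundary lying over $S$ we use (\ref{first}). On the rest we write $\log|h_n|^2=\log(\kappa|h_n|^2)-\log\kappa$. Applying Jensen's inequality on each part, we get
\[
|h_n(o)|^2\le C\,e^{2L_S(l,n-1)}\Bigl(\frac{A_n}{\vartheta}\Bigr)^{\vartheta}\Bigl(\frac{B_n}{1-\vartheta}\Bigr)^{1-\vartheta}.
\]
Here $\vartheta^{-\vartheta}(1-\vartheta)^{\vartheta-1}\le2$. By (\ref{super}), $L_S(l,n-1)\le L_S(l,r)+C$. Summing over $n$ and using H\"older's inequality, we obtain (\ref{key}).
\end{proof}

The variables $A$ and $B$ do not depend on $S$. We may therefore choose $S$ after the potential has been sampled, and we shall do so in every application.

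\section{Proofs of the criteria and applications}

\begin{proof}[Proof of Theorem \ref{t:rel}]
Fix $E_1<2<R$, and choose $l$ so that $|V(n)|\le R-2$ for $n>l$. Let $r_j$ be the first $r$ with $M_r\ge2^j$. For large $j$, apply Proposition \ref{p:key} to the window $(l,r_j]$. By Markov's inequality and the Borel--Cantelli lemma, almost surely $A\le j^2$ and $B\le j^22^j$ for all large $j$.

Let $S$ be any of the sets given by Lemma \ref{l:junction}(ii). By (\ref{h0}) and (\ref{key}),
\[
\sum_{l<n\le r_j}e_n^2=O\bigl(j^2\,2^{j(1-\nu(S))}\bigr).
\]
If $r_{j-1}<N\le r_j$, then $M_N\ge2^{j-1}$. Hence the left side of (\ref{rel}) is at most $1-\nu(\Sac\cap I)$.

Now let $E_1$ and $R$ tend to $2$ along a sequence. On $\Gamma$, the measure $\nu$ is dominated by normalized arc length, and $\nu(\Gamma)\to1$. It follows that $\nu\to\omega_2$ in total variation, which proves (\ref{rel}).
\end{proof}

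\begin{proof}[Proof of Theorem \ref{t:main}]
Assume that $a\notin L^2$. The spectrum outside $\overline\Lambda$ is discrete, so it is enough to work on a fixed compact interval $I\subset\Lambda$. In the continuum we may assume that the shift by one is ergodic. Indeed, this is true of all but countably many shifts \cite{PS}, and we can rescale $x$. For a window $J=(l,r]$ put $M_J=\sum_{n\in J}a(n)^2$.

\emph{Step 1: reduction to a stationary sequence.} We show that there is a bounded stationary ergodic sequence $Y_n$, not identically zero, with the following property. For every window $J$ there are variables $A_J,B_J\ge0$ with $\EE A_J\le C$ and $\EE B_J\le C(1+M_J)$, such that almost surely, for all $S\subset I$,
\begin{equation}\label{work}
\sum_{n\in J}a(n)^2|Y_n|^2\le Ce^{2L_S(l,r)}A_J^{\nu(S)}B_J^{1-\nu(S)}+Ca(l)^2(1+M_J).
\end{equation}

Suppose first that the negative half-line does not determine $X$. Let $\FF_n$ be generated by the restriction of $X$ to $(-\infty,n]$. On the lattice, take $Y_n=X(n)-\EE[X(n)\mid\FF_{n-1}]$. Then (\ref{work}) follows at once from (\ref{h0}) and (\ref{key}).

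In the continuum, let $k=\sqrt o$ and
\[
\hat X_n=\int_0^\infty X(n+t)e^{2ikt}\,dt,\qquad
Y_n=\EE[\hat X_{n-1}\mid\FF_n]-\EE[\hat X_{n-1}\mid\FF_{n-1}].
\]
Suppose that $Y_1$ vanished for every choice of $o\in G$. By uniqueness of the Laplace transform, we would have $\EE[X(t)\mid\FF_1]=\EE[X(t)\mid\FF_0]$ for a.e.\ $t>0$. Then the restriction of $X$ to $(0,1)$ would be $\FF_0$-measurable. By stationarity the same would hold for all of $X$, contrary to our assumption. We may therefore fix $o$ with $Y_1\not\equiv0$.

By (\ref{born}) and Taylor's formula for $\phi$,
\[
\bigl|f_{n-1}(o)-f_*(o)+\phi'(ik)\,a(n)\hat X_{n-1}\bigr|\le C\epsilon_n+C\epsilon_n',
\]
where
\[
\epsilon_n=\int_0^\infty(a\chi_J)(n-1+t)^2e^{-2t\im k}\,dt,\qquad
\epsilon_n'=\int_0^\infty\bigl|(a\chi_J)(n-1+t)-a(n)\bigr|e^{-2t\im k}\,dt .
\]
These numbers are nonrandom. We have $\epsilon_n\le Ca(l)^2$ and $\sum_{n\in J}\epsilon_n\le C(1+M_J)$. The function $a\chi_J$ has total variation at most $2a(l)$, so $\sum_{n\in J}\epsilon_n'\le Ca(l)$. Taking conditional expectations, we obtain
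\[
\sum_{n\in J}\bigl|h_n(o)+\phi'(ik)\,a(n)Y_n\bigr|^2\le Ca(l)^2(1+M_J).
\]
Since $\phi'(ik)\neq0$, this and (\ref{key}) give (\ref{work}).

If instead the positive half-line does not determine $X$, we reflect the window and use the reversed filtration. Reflection does not change $\|T(l,r)\|$. The estimates above used only the supremum, the total variation and the $L^2$ norm of $a\chi_J$. So (\ref{work}) holds in this case too.

\emph{Step 2: proof of {\rm(a)}.} Let $\sigma^2=\EE|Y_1|^2>0$. Fix $l$ so large that the factor $Ca(l)^2$ in (\ref{work}) is less than $\sigma^2/2$. Choose windows $J_j=(l,r_j]$ with $M_{J_j}\asymp2^j$. The weights $a(n)^2$ are monotone and have infinite sum. By the ergodic theorem and summation by parts, almost surely the left side of (\ref{work}) is $(\sigma^2+o(1))M_{J_j}$. Also, almost surely $A_{J_j}\le j^2$ and $B_{J_j}\le j^22^j$ for large $j$. Hence, for all $S\subset I$,
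\[
e^{2L_S(l,r_j)}\ge c\,j^{-2}\,2^{j\nu(S)} .
\]
Thus $L_S$ is unbounded whenever $|S|>0$. By Lemma \ref{l:junction}(ii), $|\Sac\cap I|=0$.

\emph{Step 3: growth of the transfer matrices.} Now let $a(x)\asymp x^{-\alpha}$ with $0<\alpha<\frac12$. Fix $\epsilon\in(0,1-2\alpha)$ and a compact interval $I'$ in the interior of $I$. Put $N=N_j=2^{j^4}$. Divide $(N,2N]$ into
\[
K\asymp N^{1-2\alpha-\epsilon}
\]
windows, each of length comparable to $N^{2\alpha+\epsilon}$. For each of them $M_J\asymp N^\epsilon$.

Almost surely, the following two statements hold for all large $j$. First, by the ergodic theorem, $\sum_{N<n\le2N}|Y_n|^2\ge\sigma^2N/2$. Since $Y_n$ is bounded, at least $cK$ of the windows satisfy $\sum_{n\in J}a(n)^2|Y_n|^2\ge cN^\epsilon$. Second, by Markov's inequality and the Borel--Cantelli lemma,
\[
\sum_J\bigl(A_J+N^{-\epsilon}B_J\bigr)\le j^2K .
\]
So all but at most $K/j$ of the windows satisfy $A_J\le j^3$ and $B_J\le j^3N^\epsilon$.

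At least $cK/2$ windows have both properties. For these, the last term in (\ref{work}) is $O(N^{\epsilon-2\alpha})$, which is negligible. Let $S\subset I'$ be any set with $|S|\ge j^{-2}$, so that $\nu(S)\ge cj^{-2}$. For each such window $(l,r]$, inequality (\ref{work}) gives
\[
2L_S(l,r)\ge\epsilon\,\nu(S)\log N-C\log j\ge c'j^2 .
\]
For the remaining windows, and for $(0,N]$, we use $L_S\ge0$. Applying (\ref{super}) $K$ times, we find that for large $j$,
\[
L_S(0,2N)\ge c''Kj^2-CK>K .
\]
Since $\nu(S)\le1$, it follows that the set $\{E\in I':\log\|T(0,2N)\|\le K\}$ has measure less than $j^{-2}$. By the Borel--Cantelli lemma, for a.e.\ $E\in I'$ and all large $j$,
\begin{equation}\label{low}
\log\|T(0,2N_j)\|\ge cN_j^{1-2\alpha-\epsilon}.
\end{equation}

To pass to all $n$, apply (\ref{weak}) with $l=0$ and $t=r^3$, and sum over the pairs $n\le r$. This shows that for a.e.\ $E\in I$ and all large $r$,
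\begin{equation}\label{mono}
\|T(0,n)\|\le r^3\|T(0,r)\|\qquad\text{for all }n\le r .
\end{equation}
We have $\log N_{j+1}/\log N_j\to1$, and $\epsilon$ is arbitrary. Hence (\ref{low}) and (\ref{mono}) give $\log\|T(0,n)\|\ge n^{1-2\alpha-o(1)}$.

For the upper bound, (\ref{DK}) and the Borel--Cantelli lemma give $\log\|T(0,2^j)\|\le j^22^{j(1-2\alpha)}$ for a.e.\ $E\in I$ and large $j$. Again (\ref{mono}) extends this to all $n$.

\emph{Step 4: localization.} Fix an energy at which these bounds hold, and write $T_n=T(0,n)$. Let $v_n$ be a unit vector with $|T_nv_n|=\|T_n\|^{-1}$. The one-step matrices are bounded, so the angle between the lines through $v_n$ and $v_{n+1}$ is $O(\|T_n\|^{-2})$; see \cite[Section 8]{LS}. These lines therefore converge to the line through some unit vector $v$. By (\ref{mono}), for large $n$,
\[
\|T_n\|^{-1}\le|T_nv|\le\|T_n\|^{-1}+C\|T_n\|\sum_{r\ge n}\|T_r\|^{-2}\le C\sum_{r\ge n}r^3\|T_r\|^{-1}.
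\]
Thus $|T_nv|=\exp(-n^{1-2\alpha+o(1)})$.

We have found such a solution for a.e.\ $E\in\Lambda$. By spectral averaging \cite{SW}, for a.e.\ boundary condition the spectral measure in $\overline\Lambda$ is pure point and is carried by these energies. This completes the proof.
\end{proof}

It remains to construct the examples. Write $E=2\cos k$, and let $W$ be a lattice potential supported on $\{0,\dots,d\}$. Let $\psi$ be the solution equal to $e^{ikn}$ to the right of the support. To the left of the support, $\psi(n)=c_+e^{ikn}+c_-e^{-ikn}$. For real $k\in(0,\pi)$, we write $\gamma_W$ for the quantity (\ref{gam}). The standard scattering identities are
\begin{equation}\label{scat}
e^{\gamma_W}=|c_+|^2=1+|c_-|^2,\qquad |c_-|=\frac{|\beta|}{2\sin k},\qquad \beta=\sum_nW(n)\psi(n)e^{ikn}.
\end{equation}
To first order in $W$, we have $\beta=\sum_nW(n)\xi^n$ with $\xi=e^{2ik}$.

\begin{proof}[Proof of Theorem \ref{t:sharp}]
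(a) We use a sparse construction in the manner of \cite{Pe}. Let $S=\{2\cos k:|k-\frac\pi2|\le\frac{\pi\theta}2\}$, so that $\omega_2(S)=\theta$. The corresponding values of $\xi$ fill a symmetric arc of normalized length $\theta$.

For $j\ge1$ put $t=2^j$. Consider the outer function with modulus $t^{\theta-1}$ on this arc and $t^\theta$ on the rest of the circle. It has real coefficients and equals one at the origin. A sufficiently long Taylor polynomial $q_j$ of this function satisfies
\[
q_j(0)=1,\qquad \|q_j\|_{H^2}\le t^\theta,\qquad \int_S|q_j(e^{2ik})|^2\,dE\le Ct^{2\theta-2}.
\]
Let $W_j$ be the sequence of coefficients of $\epsilon_jq_j$. By (\ref{scat}), we can choose $\epsilon_j>0$ so small that
\[
\|W_j\|_\infty\le1/j,\qquad \int_S\gamma_{\pm W_j}\,dE\le C\epsilon_j^2t^{2\theta-2}.
\]
We can also arrange that $K_j=j^{-2}t^{2-2\theta}\epsilon_j^{-2}$ is an integer.

At stage $j$ we append $K_j$ copies of $W_j$ to the potential. Each copy is multiplied by an independent symmetric random sign and is preceded by a gap of zeros.

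The gaps are chosen as follows. If a block $W'$ is placed at distance $L$ after a finitely supported potential $W$, then $\gamma$ for the combined potential equals
\[
\gamma_W+\gamma_{W'}+2\log|1+b(k)e^{2ikL}| .
\]
Here $b$ is continuous, does not depend on $L$, and satisfies $|b|<1$ on $S$. Expanding the logarithm and using the Riemann--Lebesgue lemma, we see that the integral of the last term over $S$ tends to zero as $L\to\infty$. At each step there are only finitely many sign patterns. We can therefore choose nonrandom gaps so that the sum of these integrals is at most one for every pattern.

At the ends of the blocks we then have $\int_S\gamma_{(0,r]}\,dE\le1+C\sum j^{-2}$. Hence $\Sac$ contains almost all of $S$, and $\omega_2(\Sac)\ge\theta$.

Take the natural filtration. At the first site of each block of stage $j$ we have $e_n=\pm\epsilon_j$. If $N$ is the end of stage $j$, then
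\[
\sum_{n\le N}e_n^2\ge K_j\epsilon_j^2=j^{-2}4^{j(1-\theta)},\qquad M_N\le\sum_{i\le j}i^{-2}4^i\le C4^j .
\]
So $M_N\to\infty$, and the left side of (\ref{rel}) is at least $1-\theta$. Together with Theorem \ref{t:rel}, this proves (a).

(b) For each $d\ge1$ we construct a block $W=(\epsilon_d,W')$, with $W'\in\mathbb R^{2d}$, for which $\beta$ vanishes to order $d$ at $\xi=i$. Write
\[
\beta=\sum_{n=0}^{2d}W(n)\xi^n+\mathcal N(\xi,W).
\]
This is a polynomial in $W$, and it is analytic in the disc $|\xi-i|\le\frac12$. For $\|W\|_\infty\le1$, the recurrence for $\psi$ gives $|\beta|\le C_1^d$ on this disc, even for complex $W$. By the Schwarz lemma in $W$, after increasing $C_1\ge2$, we also have $|\mathcal N|\le C_1^d\|W\|_\infty^2$.

Let $g$ be analytic in the same disc. There is a unique real polynomial $\mathcal Pg=\sum_{n=1}^{2d}W'(n)\xi^n$ that agrees with $g$ to order $d$ at $i$. It is obtained by Hermite interpolation of $g(\xi)/\xi$ at $i$ and of the conjugate data at $-i$. Hermite's contour formula, on the circles of radius $\frac12$ about $\pm i$, bounds the coefficients of $\mathcal Pg$ by $C_1^d\sup|g|$, after a further increase of $C_1$.

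Put $\epsilon_d=C_1^{-6d}$. The continuous map $W'\mapsto-\mathcal P(\epsilon_d+\mathcal N)$ sends the ball $\|W'\|_\infty\le2C_1^d\epsilon_d$ into itself. By Brouwer's theorem it has a fixed point, which is the required block. For this block, the Schwarz lemma in $\xi$ gives $|\beta|\le(2C_1|\xi-i|)^d$. Hence there is an interval $S$ around $E=\sqrt2$, depending only on $p$, on which $|c_-|\le\epsilon_d^{p+1}$ for every $d$.

Now divide the half-line into consecutive slots. For each $d\ge d_0$ we use $\lceil\epsilon_d^{-p}\rceil$ slots of length $2d+1$. We fill them one at a time, either with the block just constructed or with zeros. We always choose an option for which $\Delta_n$ errs by at least $\epsilon_d/2$ at the first site of the slot. The errors are then not in $\ell^p$. The potential tends to zero, and $|V|\le R-2$ if $d_0$ is large.

In the basis $e^{\pm ikn}$, the transfer matrix across a slot has norm at most $1+2|c_-|$. On $S$, the sum of $|c_-|$ over all slots is at most $2\sum_d\epsilon_d<\infty$. So $\gamma_{(0,r]}$ is bounded on $S$ when $r$ runs through the ends of the slots. Hence $\Sac$ contains almost all of $S$.
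\end{proof}

Two questions remain open here. We have not shown that the threshold $2/\omega_R(\Sac)$ in Theorem \ref{t:oracle} is optimal, only that no fixed $p$ works for all potentials. Also, at the critical rate $a(x)\asymp x^{-1/2}$, Theorem \ref{t:main} shows that the spectrum is singular, but it does not separate the point and singular continuous parts, as \cite{KU} does for its model.

\begin{thebibliography}{99}

\bibitem{BGL} C.~I.~Byrnes, T.~T.~Georgiou and A.~Lindquist, \emph{A generalized entropy criterion for Nevanlinna--Pick interpolation with degree constraint}, IEEE Trans. Automat. Control 46 (2001), 822--839.

\bibitem{CK} M.~Christ and A.~Kiselev, \emph{Absolutely continuous spectrum for one-dimensional Schr\"odinger operators with slowly decaying potentials: some optimal results}, J. Amer. Math. Soc. 11 (1998), 771--797.

\bibitem{DK} P.~Deift and R.~Killip, \emph{On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials}, Comm. Math. Phys. 203 (1999), 341--347.

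\bibitem{DSS} F.~Delyon, B.~Simon and B.~Souillard, \emph{From power pure point to continuous spectrum in disordered systems}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 42 (1985), 283--309.

\bibitem{Kil} R.~Killip, \emph{Perturbations of one-dimensional Schr\"odinger operators preserving the absolutely continuous spectrum}, Int. Math. Res. Not. 2002, no.~38, 2029--2061.

\bibitem{KS} R.~Killip and B.~Simon, \emph{Sum rules for Jacobi matrices and their applications to spectral theory}, Ann. of Math. 158 (2003), 253--321.

\bibitem{Kis1} A.~Kiselev, \emph{Absolutely continuous spectrum of one-dimensional Schr\"odinger operators and Jacobi matrices with slowly decreasing potentials}, Comm. Math. Phys. 179 (1996), 377--400.

\bibitem{Kis2} A.~Kiselev, \emph{Preservation of the absolutely continuous spectrum of Schr\"odinger equation under perturbations by slowly decreasing potentials and a.e. convergence of integral operators}, arXiv:math/9610216.

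\bibitem{KLS} A.~Kiselev, Y.~Last and B.~Simon, \emph{Modified Pr\"ufer and EFGP transforms and the spectral analysis of one-dimensional Schr\"odinger operators}, Comm. Math. Phys. 194 (1998), 1--45.

\bibitem{Ko} S.~Kotani, \emph{Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators}, in: Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, 1984, 225--247.

\bibitem{KU} S.~Kotani and N.~Ushiroya, \emph{One-dimensional Schr\"odinger operators with random decaying potentials}, Comm. Math. Phys. 115 (1988), 247--266.

\bibitem{Kr} H.~Kr\"uger, \emph{Multiscale analysis for ergodic Schr\"odinger operators and positivity of Lyapunov exponents}, J. Anal. Math. 115 (2011), 343--387.

\bibitem{LS} Y.~Last and B.~Simon, \emph{Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schr\"odinger operators}, Invent. Math. 135 (1999), 329--367.

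\bibitem{Le} F.~Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, in: Lyapunov Exponents, Lecture Notes in Math. 1186, Springer, 1986, 56--73.

\bibitem{Pe} D.~B.~Pearson, \emph{Singular continuous measures in scattering theory}, Comm. Math. Phys. 60 (1978), 13--36.

\bibitem{PS} C.~Pugh and M.~Shub, \emph{Ergodic elements of ergodic actions}, Compositio Math. 23 (1971), 115--122.

\bibitem{R1} C.~Remling, \emph{The absolutely continuous spectrum of one-dimensional Schr\"odinger operators with decaying potentials}, Comm. Math. Phys. 193 (1998), 151--170.

\bibitem{R2} C.~Remling, \emph{The absolutely continuous spectrum of Jacobi matrices}, Ann. of Math. 174 (2011), 125--171.

\bibitem{S1} B.~Simon, \emph{Some Jacobi matrices with decaying potential and dense point spectrum}, Comm. Math. Phys. 87 (1982), 253--258.

\bibitem{S2} B.~Simon, \emph{Kotani theory for one dimensional stochastic Jacobi matrices}, Comm. Math. Phys. 89 (1983), 227--234.

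\bibitem{SW} B.~Simon and T.~Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. 39 (1986), 75--90.

\bibitem{We} J.~Weidmann, \emph{Zur Spektraltheorie von Sturm--Liouville-Operatoren}, Math. Z. 98 (1967), 268--302.

\end{thebibliography}

\end{document}
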